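\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\sR}{{}^{*}\mathbb{R}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\F}{\mathbf{F}}
\newcommand{\Ho}{\mathcal{H}}
\newcommand{\Pa}{\partial}

\begin{document}

\title{On trisection genus and simplicial volume of $4$--manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the simplicial volume of a closed oriented smooth $4$--manifold is bounded above by a function of its trisection genus.
Such a bound was known for Einstein manifolds, while the corresponding statement for the Heegaard genus of $3$--manifolds is false.
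The proof is an induction on the complexity of surfaces, based on hyperbolicity of curve graphs and geometrization of $3$--manifolds.
\end{abstract}

\maketitle

\section{Introduction}

Every closed oriented smooth $4$--manifold $X$ has a \emph{trisection} in the sense of Gay and Kirby \cite{GK}: it is a union of three $4$--dimensional $1$--handlebodies which meet pairwise in $3$--dimensional handlebodies, and all together in a closed surface.
The least genus of such a surface is the \emph{trisection genus} $g(X)$, which plays the role of the Heegaard genus.
The gluing maps of a trisection can be arbitrarily complicated mapping classes, so it is a basic problem to decide which invariants of $X$ are controlled by the genus alone.
The Betti numbers and the rank of the fundamental group clearly are.
For Gromov's simplicial volume $\|X\|$ \cite{Gromov}, the analogy with dimension three suggests a negative answer, since the cyclic covers of a fibered hyperbolic $3$--manifold have bounded Heegaard genus and unbounded volume.

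On the other hand, Chu and Tillmann \cite{CT} deduced from the Gromov--Hitchin--Thorpe inequality that $\|X\|\le 7776\pi^2g(X)$ when $X$ is Einstein.
Without a geometric hypothesis, the closest results we know are the vanishing of simplicial volume for mapping tori of $3$--manifolds, due to Bucher and Neofytidis \cite{BN}, and for $4$--dimensional open books, due to Kastenholz \cite{Kastenholz}.
In this paper we settle the problem in general: there is a function $C$ such that
\[
\|X\|\le C(g(X))
\]
for \emph{every} closed connected oriented smooth $4$--manifold (Theorem~\ref{T:main}).
In particular, maps of large degree onto a $4$--manifold of positive simplicial volume force the domain to have large trisection genus (Corollary~\ref{C:degree}).
We argue by contradiction in an ultrapower, and obtain no explicit function $C$.

In a $3$--manifold of bounded genus, volume accumulates in product regions $F\times I$ whose two ends differ by a complicated mapping class (compare \cite{BMNS}).
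We will show that the contributions of these regions cancel in a closed $4$--manifold.
We first determine which triangulations of the boundary of a $3$--manifold extend over it with bounded complexity (Proposition~\ref{P:anchors}).
This relies on the work of Masur and Minsky \cite{MM1,MM3} and on an induction over Dehn fillings in the spirit of \cite{RY}.
We next study decompositions of a $3$--manifold into such bounded pieces and product regions.
The main point is that product regions of a given topological complexity can be removed in an essentially unique way (Theorem~\ref{T:descriptions}).
Here we use Newman's diamond lemma \cite{Newman}, as in the theory of roots \cite{HM}, and a variant of Hatcher's flow \cite{Hatcher}.
Lastly, given a bounded $4$--cocycle, we assign compatible correction terms to all product regions (Proposition~\ref{P:psi}).
The obstruction to doing so is carried by surface bundles over surfaces, and we show that it vanishes by shortening a graph in the base, a method that goes back to Ol'shanskii \cite{Olshanskii}.

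\section{Preliminaries}

Manifolds are compact and oriented unless otherwise stated.
Surfaces are connected, while $3$--manifolds need not be.
We freely use the prime and JSJ decompositions, geometrization and Mostow rigidity, together with the following facts about $3$--manifolds whose boundary consists of tori \cite{Thurston,Soma}.
\begin{itemize}
\item Dehn fillings of a hyperbolic manifold are hyperbolic if finitely many slopes are excluded on each cusp. As the slopes tend to infinity they converge geometrically to the original manifold, and the lengths of the cores tend to zero.
\item Simplicial volume is additive along spheres and incompressible tori, and subadditive along arbitrary tori. Its values form a well-ordered set.
\item Any Dehn filling of a hyperbolic manifold strictly lowers simplicial volume. (A non-hyperbolic filling is dominated by a hyperbolic orbifold filling.)
\end{itemize}

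\subsection{Ultrapowers}

Fix a non-principal ultrafilter on $\mathbb{N}$.
An \emph{internal} object is a sequence of ordinary objects up to equality almost everywhere, and it is \emph{standard} if the sequence is constant.
Ordinary theorems apply to internal objects term by term.
An element of the ultrapower $\sR$ is \emph{finite} if it is bounded by a standard number.
We denote by $\A$ the real vector space $\sR/\{\text{finite numbers}\}$.

From Section~\ref{S:bounded} on, all manifolds and maps are internal, and all surfaces have standard topological type.
The words ``finite'' and ``finitely many'' always refer to standard numbers, whereas an \emph{internal sequence} may have infinite length $L\in{}^*\mathbb{N}$.
A manifold with some distinguished subpolyhedra is also called standard if it is homeomorphic to a standard one, that is, if the whole configuration can be triangulated with finitely many simplices.

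We call a property \emph{open} if it is a countable union of internal properties.
Being finite and being standard are open.
By countable saturation, if a countable intersection of internal sets is contained in a countable union of internal sets, then a finite subintersection is contained in a finite subunion.
We will use the following consequences.
\begin{itemize}
\item[(S1)] If each element $s$ of an internal set admits an object with a given open property, then these objects can be chosen internally in $s$, with a uniform finite bound.
\item[(S2)] A set which is both a countable union and a countable intersection of internal sets is internal.
\end{itemize}

\subsection{Curve graphs and markings}

The \emph{level} of a surface $F$ of genus $h$ with $b$ boundary components is $\max\{0,3h-3+b\}$.
If the level is positive, a \emph{curve} in $F$ means an essential non-peripheral simple closed curve, and $\mathcal{C}(F)$ denotes the curve graph (the Farey graph in level $1$).

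\begin{theorem}[Masur--Minsky \cite{MM1,MM3}]\label{T:MM}
The following hold, with constants depending only on $F$.
\begin{enumerate}
\item The graph $\mathcal{C}(F)$ is hyperbolic. The shortest curves along a Teichm\"uller geodesic segment lie at bounded Hausdorff distance from a geodesic of $\mathcal{C}(F)$ joining the first to the last.
\item Suppose that $F\subset\Pa M$ and that no component of $\Pa F$ bounds a disk in the $3$--manifold $M$. Any two curves in $F$ which bound disks in $M$ are joined by a sequence of such curves, consecutive ones being disjoint, at bounded Hausdorff distance from a geodesic joining them.
\end{enumerate}
\end{theorem}

\noindent
Part (2) is \cite[Theorem 1.2 and Proposition 2.1]{MM3}.
The assertion on disks is stated there for closed $F$, but closedness only serves to exclude peripheral curves, as our hypothesis does.
In level $1$ the same surgery shows that at most one curve bounds a disk.

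Now let $F$ be internal.
A \emph{galaxy} is a maximal set of curves at finite distance from one another in $\mathcal{C}(F)$.
A set of galaxies is \emph{convex} if its union contains all geodesics between its points.
A \emph{marking} of $F$ is a triangulation with finitely many simplices.
Two markings are \emph{close} if, after an isotopy, they have a common subdivision with finitely many simplices.
A curve is \emph{short} in a marking $p$ if it is homotopic to an edge loop of finite length.
The short curves lie in a single galaxy, denoted by $[p]$.
Finitely many curves with pairwise finite intersection numbers are short in a common marking.

\subsection{Chains with amenable vertex stabilizers}\label{S:chains}

Let $G$ be a group and $\Omega_G$ the set of cosets $Ag$ of its amenable subgroups $A$.
The group $G$ acts on $\Omega_G$ by left translation, with amenable stabilizers.
Hence bounded invariant alternating cochains on $\Omega_G$ compute the bounded cohomology of $G$ isometrically \cite[Chapter 4]{Frigerio}.
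By the mapping theorem and duality \cite{Gromov}, if $X$ is a closed connected $4$--manifold and $G=\pi_1X$, there is an invariant alternating $4$--cocycle $\omega$ on $\Omega_G$ such that
\begin{equation}\label{E:dual}
|\omega|\le1,\qquad \langle\omega,[X]\rangle=\|X\|.
\end{equation}

By a \emph{$G$--space} we mean a polyhedron $Z$ with a principal $G$--bundle.
Maps of $G$--spaces are bundle maps.
For connected $Z$, pull the bundle back to the universal cover, and let $\Omega(Z)$ be the set of orbits of amenable subgroups of $\pi_1Z$ in its total space.
Let $C_*(Z)$ be the complex of real alternating chains of the full simplex on $\Omega(Z)$, modulo the action of $\pi_1Z$.
For disconnected $Z$ we take the direct sum.
The complex $C_*(Z)$ is functorial.
A trivialization over the universal cover gives a map $\Omega(Z)\to\Omega_G$, unique up to translation, so $\omega$ defines a natural cocycle on $C_*(Z)$.

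The homology $\Ho_*(Z)$ of $C_*(Z)$ depends only on $\Gamma=\pi_1Z$.
It is the real homology of $E\Gamma/\Gamma$, where $E\Gamma$ is a classifying space for the family of amenable subgroups.
Any $\Gamma$--set with amenable stabilizers, in which every amenable subgroup fixes a point, can be used in place of $\Omega(Z)$ to compute it.
It vanishes in positive degrees if $\Gamma$ is amenable.

\begin{lemma}\label{L:vanishing}
If $Z$ is a surface or a Seifert manifold, or if $\pi_1Z$ is finitely generated and free, then $\Ho_k(Z)=0$ for $k\ge3$.
If $Z$ is a $3$--manifold, then $\Ho_k(Z)=0$ for $k\ge4$.
\end{lemma}

\begin{proof}
Suppose that $\Gamma$ acts on a complex $Y$ of dimension at most $d$ in which every amenable subgroup has contractible fixed set.
Then $Y\times E\Gamma$ is another model of $E\Gamma$.
Suppose further that cells of positive dimension have amenable stabilizers, and that $\Ho_k$ of each vertex stabilizer vanishes for $k>d$.
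Filtering by the skeleta of $Y$, we see that $\Ho_k$ of $\Gamma$ vanishes for $k>d$.

If $\Gamma$ acts on $\mathbb{H}^d$ as a lattice with amenable kernel, where $d=2$ or $3$, we obtain such a $Y$ by collapsing each member of an invariant family of disjoint cusp horoballs to a point, and coning off every axis.
Indeed, an infinite elementary subgroup of the lattice fixes exactly one of the new vertices and nothing else, while the fixed set of a finite subgroup remains contractible.
This proves the first assertion, and the second for hyperbolic manifolds.
If $\Gamma$ acts acylindrically on a tree with amenable edge stabilizers, we similarly cone off every axis, since an amenable subgroup then either fixes a point or preserves a unique axis.
This applies to free products.
It also applies to the JSJ tree of a closed irreducible $3$--manifold with non-amenable fundamental group, which is acylindrical by \cite[Lemma 2.4]{WZ}.
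The second assertion follows for closed manifolds, and any $3$--manifold is a retract of its double.
\end{proof}

\section{Markings of bounded $3$--manifolds}\label{S:bounded}

A \emph{sided manifold} is a $3$--manifold $M$ with finitely many boundary components and finitely many disjoint annuli in $\Pa M$, called \emph{sutures}.
The components of the rest of $\Pa M$ are its \emph{sides}.
A marking $p=(p_\sigma)$ of $M$ consists of a marking of each side $\sigma$.
We say that $(M,p)$ is \emph{bounded}, or that $p$ is \emph{admissible}, if $(M,p)$ becomes standard after cutting along finitely many disjoint tori in the interior.
This property is open, and the following operations preserve it.
\begin{itemize}
\item[(B1)] Replacing markings by close ones; adding or erasing short sutures; gluing two sides whose markings are close; attaching $1$--handles, or $2$--handles along sutures; gluing or filling boundary tori; $0$--surgery.
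\item[(B2)] Applying to $p_\sigma$ a possibly infinite power of the Dehn twist along a short curve. We call this a \emph{twist}. It amounts to Dehn surgery on a parallel copy of the curve.
\item[(B3)] Changing the marking of a side of level $0$. For a torus we cut along a parallel torus, and on other surfaces of level $0$ all markings are close.
\end{itemize}

A side is \emph{free} if the core of an adjacent suture bounds a disk in $M$.
It is \emph{active} if it has positive level and is not free.
In this section we describe the admissible markings on the active sides.

\begin{proposition}\label{P:anchors}
Suppose that $M$ has an admissible marking.
Then some of its active sides are arranged in \emph{parallel pairs}, and each active side carries a non-empty set of curves, called \emph{anchors}, with a reflexive symmetric relation of being \emph{neighbors}, so that the following hold.
\begin{enumerate}
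\item The sides $\sigma,\sigma'$ of a parallel pair cobound a product in $M$, after a disk and a collar of the boundary are removed from each. We use it to identify them. All their curves are anchors. Every orientation preserving homeomorphism of $\sigma$ fixing $\Pa\sigma$ extends, up to isotopy, to a homeomorphism of $M$ which is the identity on the sides other than $\sigma,\sigma'$.
\item Call a choice of one anchor on each active side, agreeing on parallel pairs, a \emph{system of anchors}. Every admissible marking can be changed by finitely many twists so that some system of anchors is short.
\item If two systems of anchors are neighbors on each active side, then both are short in one admissible marking.
\item Any two anchors of a side are joined by an internal sequence of neighbors at finite Hausdorff distance from a geodesic joining them.
\end{enumerate}
\end{proposition}

\noindent
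Let $Z_\sigma$ be the set of galaxies of anchors of $\sigma$.
It is convex by (4), and (2) and (3) give the following statement.
\begin{itemize}
\item[$(\dagger)$] The tuples $([p_\sigma])_{\sigma\text{ active}}$ with $p$ admissible are exactly the tuples in $\prod_\sigma Z_\sigma$ which agree on parallel pairs.
\end{itemize}
To prove the proposition we first need to see that the canonical decompositions of $M$ have bounded complexity.
Doubles are always taken along the sides, so that sutures give rise to boundary tori.

\begin{lemma}\label{L:structure}
After finitely many twists, a bounded $(M,p)$ is obtained from a bounded $(M_0,p_0)$ by attaching finitely many $1$--handles along triangles of $p_0$ and performing finitely many $0$--surgeries.
The belt circles of the handles are cores of sutures or essential loops in sides.
Each component of $M_0$ is irreducible, and either has $\pi_1$--injective sides or is a solid torus with sides of level $0$.
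Moreover, if $\sigma$ is a side of $M_0$ of positive level, one of the following holds for the JSJ decomposition of the double of its component.
\begin{itemize}
\item[(i)] The tori meet $\sigma$ in a non-peripheral curve, and all such curves are short.
\item[(ii)] Up to collars, $\sigma$ is a totally geodesic surface in a hyperbolic piece, and its systoles are short.
\item[(iii)] Up to collars, $\sigma$ is a horizontal boundary component of an $I$--bundle $W\subset M_0$ whose double is a Seifert piece, and the marking on the horizontal boundary of $W$ is close to a lift of a marking of the base.
\end{itemize}
\end{lemma}

\begin{proof}
Cut $M$ along tori to obtain a standard manifold, and apply the following steps to it.
The traces of the disks along which we cut are recorded in the marking, and later surfaces are chosen to miss them.

\emph{Step 1.}
As long as possible, cut along essential spheres and cap them with balls, and cut along disks bounded by cores of sutures or by essential non-peripheral loops in sides.
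Next, cut off and set aside a collar of each boundary torus which is made of sides and sutures.
Then cut along essential tori until each component is a Seifert manifold without sides or contains no essential torus.
All these surfaces can be taken standard.
Let $R$ be the union of the Seifert components without sides, and $N$ the union of the others.

\emph{Step 2.}
Cut $R$ into solid tori and copies of $P\times S^1$, where $P$ is a pair of pants.
Suppose that a solid torus is glued to a copy of $P\times S^1$.
If its meridian is a fiber, the union is a connected sum of two solid tori, and we cut along the sphere.
If its meridian meets the fiber once, the union is $T^2\times I$, and we absorb it into the gluings.
Both operations reduce the number of copies of $P\times S^1$.
When neither applies, reglue the pieces of $R$ to each other, and cut any $S^1\times S^2$ along a sphere.
Each component is then a solid torus or is irreducible with incompressible boundary.

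\emph{Step 3.}
Let $DN$ be the double of $N$.
Suppose that a solid torus $V$ of $R$ is glued to a torus $T\subset\Pa N$ with slope $s$.
\begin{itemize}
\item[(a)] If $T$ lies in a hyperbolic piece of $DN$ and $s$ is standard, add $V$ to $N$.
\item[(b)] If $T$ lies in a Seifert piece of $DN$, there is a vertical annulus $A$ from $T$ to a side, because $N$ has no essential tori. If $s$ meets the fiber finitely many times, twisting along $A$ makes $s$ standard at the price of a twist of the marking. Do so, and add $V$ to $N$.
\end{itemize}
If (a) or (b) applies to some $V$, perform it and return to Step 1.

We claim that this process stops.
Only finitely many cuts along disks can occur, since each simplifies the sutured boundary.
After the last one, $\|DN\|$ never increases, and it strictly decreases in (a).
So (a) occurs only finitely often.
In any later instance of (b), the slope $s$ is not the fiber, since otherwise $A$ would extend to a new disk.
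Thus the union of $V$ and a neighborhood of $T\cup A$ is a solid torus attached to the rest of $N$ along an incompressible annulus.
Spheres and incompressible tori can be isotoped off its core, so no essential ones are created.
Hence each of these instances lowers the number of tori in $\Pa N$, and the claim follows.

Let $M_0$ be the result of regluing all the tori at the end.
Every solid torus of $R$ attached to $N$ now either fills a cusp of a hyperbolic piece of $DN$ along a non-standard slope, or adds an exceptional fiber of infinite multiplicity to a Seifert piece with hyperbolic base.
The hyperbolic pieces therefore remain hyperbolic, with metrics infinitely close to the standard ones on standard compact sets, and the Seifert pieces remain Seifert with the same fibers.
This gives the assertions on irreducibility and $\pi_1$--injectivity.
It also shows that the JSJ tori meeting $\sigma$ are those of the standard manifold $DN$.
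The decomposition of $DN$ can be taken invariant under the reflection, and its three usual alternatives give (i)--(iii).
\end{proof}

\begin{corollary}\label{C:spheres}
Surgery along a sphere preserves boundedness.
If $(M,p)$ is bounded and $\Delta\subset M$ is a disk bounded by the core of a suture, then $M$ cut along $\Delta$ is bounded for the marking obtained by capping $p$.
\end{corollary}

\begin{proof}
The union of $M_0$ and the $1$--handles is irreducible and bounded.
By uniqueness of the prime decomposition relative to the boundary, any manifold obtained from $M$ by surgery along a sphere is obtained from this union, and copies of $S^3$, by finitely many $0$--surgeries.
For the second assertion, attach a $2$--handle along the suture and do surgery along the union of $\Delta$ and its core.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{P:anchors}]
Let $\sigma$ be active.
If it is compressible, its anchors are the curves which bound disks, and two anchors are neighbors if they are disjoint.

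Otherwise $\sigma$ is a side of the manifold $M_0$ of Lemma~\ref{L:structure}.
In cases (i) and (ii) we take a single anchor, namely one of the curves mentioned there.
In case (iii) the anchors are the components of preimages of simple closed geodesics in the base of $W$, for a complete hyperbolic metric of finite area on its interior.
Two of them are neighbors if their projections have finite intersection number.
If $W$ is a product whose other end is also an entire incompressible side $\sigma'$ of $M$, we declare $\sigma,\sigma'$ a parallel pair.

These alternatives and families of curves do not depend on $p$ or on the choice of $M_0$.
Indeed, the double of $M$ arises from that of $M_0$ by $0$--surgeries and connected sums with solid tori.
So the component of the double of $M_0$ containing $\sigma$ corresponds to the freely indecomposable factor containing $\pi_1\sigma$ in the fundamental group of the double of $M$.
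This factor and its peripheral subgroups determine the JSJ splitting, the Seifert fibers and the hyperbolic metrics.

Assertion (1) follows by placing any balls used for $0$--surgeries in $W$ inside one vertical tube.
Assertion (2) is Lemma~\ref{L:structure}, since a compressible active side contains the belt circle of a $1$--handle.

For (3), start with $(M_0,p_0)$, where the anchors of types (i) and (ii) are short.
In the base of each $W$ of type (iii), a homeomorphism fixing the boundary carries a pair of short curves to the given pair.
It induces a homeomorphism of $M_0$ supported in $W$, which does not move the anchors of types (i) and (ii).
After applying these homeomorphisms to $p_0$, the given anchors are short on all incompressible active sides.

Now let $\sigma$ be compressible and active.
It is obtained by tubing together some sides of $M_0$.
Take collars of these sides, the $1$--handles joining them, and any balls or solid tori which they bound in $M_0$.
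The union is a compression body $C_\sigma$, and it is $\pi_1$--injective by the normal form in free products.
Hence the two given anchors bound disjoint disks in $C_\sigma$.
Extend these to a finite system of disks cutting $C_\sigma$ into balls and a collar of its inner boundary.
Using the $1$--handles dual to this system in place of the old ones, we obtain by (B1) an admissible marking in which both anchors are short.
The $C_\sigma$ are disjoint, so this proves (3).

Assertion (4) is Theorem~\ref{T:MM}(2) for compressible sides.
It is obvious in cases (i) and (ii) and for a product $W$.
If $W$ is twisted, choose two hyperbolic metrics on the base in which the given curves have length at most $1$, and lift them to $\sigma$.
The Teichm\"uller geodesic between the lifts is invariant under the covering involution.
At each integer time choose a simple closed geodesic of bounded length in the base.
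Consecutive ones have bounded intersection number, and Theorem~\ref{T:MM}(1) applies to their lifts.
\end{proof}

\section{Description of $3$--manifolds via systems of surfaces}\label{S:descriptions}

Throughout this section $N$ is a sided manifold whose sides have level $0$.
This includes the case of a fixed marking on arbitrary sides, which we can divide into pairs of pants by short sutures.

Let $\F$ be a system of finitely many disjoint surfaces in the interior of $N$.
Its \emph{exterior} $M$ is obtained by removing a product neighborhood $F\times I$ of each $F\in\F$.
It has new sutures $\Pa F\times I$ and new sides $F^\pm$.
A \emph{description} of $N$ is a pair $\D=(\F,p)$, where $p$ is an admissible marking of $M$.
We write $p_F^\pm$ for the two resulting markings of $F$.
By (B1) and (B3), surfaces of level $0$ can be dropped from a description, and we always drop them.
We call $F$ \emph{free} if a component of $\Pa F$ bounds a disk in $M$, that is, if $F^\pm$ are free.

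We use isotopy in a slightly generalized sense.
Two systems are \emph{isotopic} if, after some open disks are removed from their surfaces, an ambient isotopy carries one to the other and matches the new boundary circles.
One disk in each surface suffices, because disks can be joined by bands.
This is an internal equivalence relation, and an isotopy identifies the surfaces of the two systems.
Let $M^\circ$ be the exterior of the punctured system.
Then $M^\circ$ is $M$ with $1$--handles attached, while $M$ is obtained from $M^\circ$ by attaching $2$--handles and doing surgery along spheres.
Hence isotopy preserves freeness and, by Corollary~\ref{C:spheres} and (B1), admissibility.

An \emph{$n$--move} between descriptions is one of the following:
\begin{itemize}
\item an isotopy;
\item a \emph{re-marking}, which replaces $p$ by any admissible marking of $M$;
\item the deletion of a surface $F$ of level at most $n$ for which $p_F^-$ and $p_F^+$ are close, or the inverse insertion.
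\end{itemize}
We write $\D\sim_n\D'$ if the descriptions are related by finitely many $n$--moves.
This relation is open.
An $n$--move is \emph{steady} if every surface $F$ of level greater than $n$ either is free before and after the move, or is not free before the move and keeps the galaxies $[p_F^\pm]$.

\begin{theorem}\label{T:descriptions}
The following hold for every $n\ge0$.
\begin{enumerate}
\item If $n\ge1$, any two descriptions with the least number of surfaces of level $n$ in their $\sim_n$--class are $\sim_{n-1}$--equivalent.
\item For each $\sim_n$--class there is a system $\F^*$ such that every description in the class can be changed to one of the form $(\F^*,p)$ by finitely many steady $n$--moves.
\item If $\D_0,\ldots,\D_L$ is an internal sequence of descriptions with $\D_s\sim_n\D_{s+1}$ for all $s$, then $\D_0\sim_n\D_L$.
\end{enumerate}
\end{theorem}

\noindent
For $n=0$ the theorem is clear, since a $\sim_0$--class consists of all descriptions on one isotopy class of systems.
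For the rest of the section we fix $n\ge1$ and assume the theorem for $n-1$.
A \emph{class} will mean a $\sim_{n-1}$--class.
The next three lemmas explain how to remove a surface of level $n$.

Let $F$ be a surface of level $n$ in $\D$.
A \emph{stack} for $F$ is a finite sequence
\[
(p_0,x_1,p_1,\ldots,x_k,p_k),\qquad p_0=p_F^-,\quad p_k=p_F^+,
\]
of markings and curves of $F$ in which $x_i$ is short in $p_{i-1}$ and in $p_i$.
We allow the empty stack when $p_F^\pm$ are close.
A stack exists exactly when $[p_F^-]=[p_F^+]$.
It defines a new description, in which $F$ is replaced by copies of $F\setminus\nu(x_i)$ at $k$ successive heights in $F\times I$, and the region between the $i$--th and the next copy is marked by $p_i$.
Here $\nu$ denotes a tubular neighborhood.
The new marking is admissible by (B1), and the new surfaces have level less than $n$.

\begin{lemma}\label{L:stack}
The class of the resulting description does not depend on the stack.
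\end{lemma}

\begin{proof}
Changing an intermediate $p_i$ is a re-marking, so only the curves matter.
A curve $x_i$ can be deleted or inserted if $x_{i-1},x_i,x_{i+1}$ have pairwise finite intersection numbers, since we can then take $p_{i-1}=p_i$.
At an end of the stack the same holds if $x_i$ and its neighbor are short in the end marking.
In particular a stack followed by its reverse can be cancelled.
It is therefore enough to cancel a part $(p,x_1,\ldots,x_k,p)$ of a stack which begins and ends with the same marking.

Represent the curves so that consecutive ones meet finitely often, and so that $x_1$ and $x_k$ meet the $1$--skeleton of $p$ finitely often.
Grow the $1$--skeleton edge by edge through an internal sequence of connected subgraphs $J_0\subset\cdots\subset J_L$.
Here $J_0$ is a point off the curves, and each step adds an interval containing at most one point of $\bigcup x_i$.
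If $x_i$ misses $J_t$, put $K_i(t)=x_i$.
Otherwise let $K_i(t)$ be the union of $J_t$ and one arc from each parallelism class of arcs of $x_i\setminus J_t$.
The graph $K_i(t)$ has finitely many edges, so the pair $(F,K_i(t))$ is standard.
Since $x_i$ is homotopic into $K_i(t)$, some curve $x_i(t)$ is homotopic to an edge loop of finite length in $K_i(t)$.

If $|i-i'|\le1$ and $|t-t'|\le1$, then $K_i(t)\cup K_{i'}(t')$ has finitely many edges.
So $x_i(t)$ and $x_{i'}(t')$ have finite intersection number.
Similarly $x_1(t)$ and $x_k(t)$ are short in $p$.
By (S1) we obtain an internal sequence of stacks.
We can pass from each to the next by replacing the curves one at a time, each replacement being an insertion followed by a deletion.
The first stack is the given one.
In the last, all curves are short in $p$, so it can be cancelled.
Theorem~\ref{T:descriptions}(3) for $n-1$ completes the proof.
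\end{proof}

We call $F$ \emph{removable} if at least one of the following operations is available:
\begin{itemize}
\item[(I)] if $[p_F^-]=[p_F^+]$, replace $F$ by a stack;
\item[(II)] if a component of $\Pa F$ bounds a disk $\Delta$ in the exterior, replace $F$ by $F\cup\Delta$.
\end{itemize}
Operation (II) gives a description by Corollary~\ref{C:spheres}.
Both operations lower the number of surfaces of level $n$ by one.

\begin{lemma}\label{L:removal}
Both operations are compositions of steady $n$--moves.
The class $\D/F$ of the result depends only on $\D$ and $F$.
\end{lemma}

\begin{proof}
To realize (I), insert the surfaces of the stack one at a time below $F$.
After inserting $F\setminus\nu(x_i)$, re-mark the region between it and $F$ by $p_i$.
At the end $F$ has equal markings and can be deleted.
To realize (II), insert above $F$ a parallel copy capped by $\Delta$, marked by $p_F^+$ on both sides.
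Then re-mark the region between the two copies by $p_F^-$ and delete $F$.
These moves do not change the markings of other surfaces.
They preserve freeness of other surfaces, since disks for them can be made disjoint from $\Delta$.

Two instances of (I) agree by Lemma~\ref{L:stack}.
Two instances of (II) which cap the same component of $\Pa F$ are isotopic.
For different components we may thus choose the disks $\Delta,\Delta'$ disjoint.
By the previous paragraph, applied in level $n-1$, both results are then in the class obtained from $F\cup\Delta\cup\Delta'$.
Finally suppose that (I) and (II) are both available.
The $(n-1)$--moves which insert the stack below $F$ take place away from $\Delta$.
By Corollary~\ref{C:spheres} they remain valid when $F$ is replaced by $F\cup\Delta$.
Afterwards $F\cup\Delta$ can be deleted, which leaves the result of (I).
\end{proof}

\begin{lemma}\label{L:invariance}
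If $\D$ and $\D'$ differ by one $(n-1)$--move and $F$ is removable in both, then $\D/F=\D'/F$.
\end{lemma}

\begin{proof}
For an isotopy, the two results are isotopic.
For an insertion or deletion we can use the same stack in both descriptions, or else a disk in the exterior of the larger system.
For a re-marking with $F$ free we can use the same disk.
It remains to consider a re-marking from $p$ to $q$ in which $F^\pm$ are active, $[p_F^-]=[p_F^+]$ and $[q_F^-]=[q_F^+]$.

We construct an internal sequence of admissible markings from $p$ to $q$ with two properties: in each marking the galaxies on $F^-$ and $F^+$ agree, and consecutive markings have a common short curve on each of $F^\pm$.
Twists have these properties.
So by Proposition~\ref{P:anchors}(2) we may assume that systems of anchors $x$ and $y$ are short in $p$ and $q$, respectively.
Join the anchors of $x$ to those of $y$ on $F^-$ and on $F^+$ as in Proposition~\ref{P:anchors}(4).
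Both sequences stay within finite distance of the same geodesic in $\mathcal{C}(F)$, and go from one end of it to the other.
Applying the mountain climbing lemma to their projections to this geodesic, we can traverse them simultaneously, possibly with backtracking, so that they remain at finite distance from each other.
A side parallel to $F^-$ or $F^+$ is made to follow its partner.
If $F^-$ and $F^+$ are parallel to each other, we instead use a geodesic on $F^-$ and its image on $F^+$.
These fellow travel because their endpoints are at finite distance.
Afterwards we move the anchors on the remaining sides.
Proposition~\ref{P:anchors}(3) and (S1) now give the required markings.

Let $r,r'$ be consecutive markings in the sequence, with common short curves $u$ on $F^-$ and $v$ on $F^+$.
By Lemma~\ref{L:stack} we can remove $F$ from $(\F,r)$ using a stack of the form
\[
(r_F^-,\,u,\,{r'}_F^{-},\ldots,{r'}_F^{+},\,v,\,r_F^+).
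\]
Re-mark the exterior of $\F$ by $r'$, and delete the two outer layers of the stack.
This shows that $(\F,r)/F=(\F,r')/F$.
The lemma follows from (S1) and Theorem~\ref{T:descriptions}(3) for $n-1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:descriptions}]
For classes $K,K'$, write $K\to K'$ if $K'=\D/F$ for some $\D\in K$.
Deleting a surface of level $n$ is an instance of (I).
So by Lemma~\ref{L:removal} the arrows generate $\sim_n$.

We claim that if $K\to K_1$ and $K\to K_2$, then either $K_1=K_2$ or both have an arrow to a common class.
Let $\F^*$ be the system provided for $K$ by assertion (2) for $n-1$.
Steady $(n-1)$--moves preserve removability.
Hence Lemma~\ref{L:invariance} gives $K_i=(\F^*,p_i)/F_i$ for $i=1,2$, and shows that this class does not depend on the marking $p_i$ in which $F_i$ is removable.
We may thus assume that $F_1\ne F_2$.

Suppose first that a side of $F_1$ and a side of $F_2$ form a parallel pair.
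By Proposition~\ref{P:anchors}(1) we can choose $p_i$ so that the two markings of $F_i$ are close.
Then $K_i$ is represented on the system $\F^*\setminus\{F_i\}$.
These two systems are isotopic through the product, so $K_1=K_2$.
Otherwise, $(\dagger)$ provides one admissible marking in which both $F_1$ and $F_2$ are removable.
The two removals can be performed in disjoint regions, and so they commute.
This proves the claim.

By Newman's lemma \cite{Newman}, each $\sim_n$--class contains a unique class $K_{\min}$ with no outgoing arrow, and all its other classes lead to $K_{\min}$ by arrows.
The descriptions with the least number of surfaces of level $n$ are therefore exactly those in $K_{\min}$.
This proves (1).

For (2), take the system provided for $K_{\min}$ by the induction hypothesis.
Let $\D$ lie in a class $K\ne K_{\min}$.
Move it steadily to $(\F_K,p)$, where $\F_K$ is the system provided for $K$.
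As above, some surface $F$ is removable in some $(\F_K,q)$.
The two sides of a parallel pair have the same level.
So by $(\dagger)$ there is an admissible marking with the galaxies of $q$ on the active sides of level $n$, and those of $p$ on the active sides of higher level.
Re-marking by it and removing $F$ are steady $n$--moves.
Repeating this, we reach $K_{\min}$, where the induction hypothesis applies.

For (3), let $m(s)$ be the least number of surfaces of level $n$ in the $\sim_n$--class of $\D_s$.
By (S1) these numbers have a finite bound, so they attain a maximum $m$ at some $t$.
Put
\begin{align*}
U&=\{s\ge t\mid \D_r\sim_n\D_t\text{ for all }r\in[t,s]\},\\
V&=\{s\ge t\mid m(r)=m\text{ for all }r\in[t,s]\}.
\end{align*}
Clearly $U\subset V$.
If $s\in V$, use (S1) to choose internally, for $r\in[t,s]$, descriptions $\D_r'\sim_n\D_r$ with $m$ surfaces of level $n$.
By (1), consecutive ones are $\sim_{n-1}$--equivalent.
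By (3) for $n-1$, all of them are, and so $s\in U$.
Thus $U=V$.
Now $U$ is a countable union of internal sets by saturation.
The set $V$ is a countable intersection of internal sets, because the condition $m(r)<m$ is open.
By (S2), $U$ is internal.
It contains $t$, and it contains $s+1$ whenever it contains $s<L$.
Hence $\D_t\sim_n\D_L$.
In the same way $\D_t\sim_n\D_0$.
\end{proof}

\section{Simplicial volume from trisections}

We can now prove the main result.

\begin{theorem}\label{T:main}
For every $g\ge0$ there is a constant $C(g)$ such that every closed connected oriented smooth $4$--manifold $X$ with a trisection of genus $g$ satisfies $\|X\|\le C(g)$.
\end{theorem}

\noindent
Fix an internal group $G$ and an internal invariant alternating $4$--cocycle $\omega$ on $\Omega_G$ with $|\omega|\le1$.
In this section all manifolds are $G$--spaces, and isomorphisms are homeomorphisms covered by bundle maps.
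A marking $p$ of a surface $F$ now includes an equivariant map from the vertices of the universal cover to $\Omega(F)$ which is constant on each lift of a boundary circle.
The sum of the triangles then gives a cycle $z_p\in C_2(F)$, whose homology class is independent of $p$.

The complexes of circles, annuli and tori are acyclic.
So a sided manifold $M$ has a fundamental class in the third homology of the mapping cone of $\bigoplus_\sigma C_*(\sigma)\to C_*(M)$.
A \emph{fundamental chain} of $(M,p)$ is a chain $c\in C_3(M)$ with $\Pa c=\sum_\sigma z_{p_\sigma}$ which represents this class.
Let $\widetilde T(M,p)$ be the set of pairs $(c,a)$ of a fundamental chain and a number in $\sR$, modulo the relation
\[
(c+\Pa b,\,a)=(c,\,a+\omega(b))\qquad(b\in C_4(M)).
\]
By Lemma~\ref{L:vanishing}, this is an $\sR$--torsor.
In the same way, the chains $u\in C_3(F)$ with $\Pa u=z_q-z_p$ define a torsor $\widetilde T(F;p,q)$, which we identify with that of $F\times I$.
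Dividing by finite numbers gives $\A$--torsors $T(M,p)$ and $T(F;p,q)$.
Note that $T(F;p,p)=\A$.

Addition of pairs gives a map $T(F;p,q)\times T(F;q,r)\to T(F;p,r)$, and lets an element of $T(\sigma;p_\sigma,q_\sigma)$ change the marking of the side $\sigma$ in $T(M,p)$.
Gluing sides with equal markings, filling a torus and attaching a $2$--handle along a suture all induce isomorphisms of torsors.
Reversing the orientation corresponds to negating pairs.

Suppose that $Z$ is standard, and let $\pi$ be the group of standard elements of $\pi_1Z$.
Let $C^f_*(Z)$ be the complex of finite sums of simplices on $\Omega(Z)$ with standard coefficients, modulo $\pi$.
Every amenable subgroup $H\subset\pi$ fixes a point of $\Omega(Z)$, namely an orbit of ${}^*H$.
Stabilizers in $\pi$ are amenable, because an internal group containing a finitely generated $H\subset\pi$ contains ${}^*H$.
Thus $C^f_*(Z)$ computes the ordinary groups $\Ho_*$ of $\pi$.
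It maps to $C_*(Z)$, and $\omega$ takes finite values on it.

If $(M,p)$ is bounded, cut it along tori into a standard manifold $N$.
The cycles $z_{p_\sigma}$ lie in $C^f_2(\sigma)$, and we can choose a fundamental chain $c\in C_3^f(N)$.
We put $\tau_0(M,p)=(c,0)\in T(M,p)$.

\begin{lemma}\label{L:tau}
The element $\tau_0(M,p)$ is independent of the choices.
\end{lemma}

\begin{proof}
First suppose that $\Pa M$ consists of tori without sutures, which we may treat like the cutting tori.
Follow the process in the proof of Lemma~\ref{L:structure}.
When a standard manifold is cut along standard spheres and tori, its fundamental class is the sum of those of the pieces.
Seifert pieces contribute zero by Lemma~\ref{L:vanishing}, and a standard filling preserves the fundamental class.
Each of these identities holds in the complex $C^f_*$ of a standard manifold.
So, without changing $(c,0)\in T(M)$, we may assume that $c$ is a fundamental cycle in $C_3^f(H)$, where $H$ is standard and hyperbolic, and the hyperbolic pieces of $M$ arise from $H$ by fillings along non-standard slopes.
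Then $H$ is the complement of the geodesics of infinitesimal length in these pieces.
Two such manifolds $H$ are therefore related by a homeomorphism compatible, up to conjugation, with the maps to $\pi_1M$.
By Mostow rigidity it is isotopic to a standard homeomorphism.
The two cycles then differ by the boundary of a chain on which $\omega$ is finite.

In general, let $c_1,c_2$ come from two choices $N_1,N_2$.
The manifolds $N_1\cup\overline{N}_1$ and $N_1\cup\overline{N}_2$, glued along the sides, are standard.
By the first case, the cycles $c_1-\overline{c}_1$ and $c_1-\overline{c}_2$ in the double of $M$ differ by $\Pa b$ with $\omega(b)$ finite.
Folding the double onto $M$ gives the same conclusion for $c_1$ and $c_2$.
\end{proof}

\noindent
It follows that $\tau_0$ is compatible with isomorphisms, reversal of orientation, gluing, filling and attaching $2$--handles.
The heart of the proof is that its dependence on the marking is the same for all $3$--manifolds with a given side.

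\begin{proposition}\label{P:psi}
There are elements $\psi(F;p,q)\in T(F;p,q)$, for all surfaces $F$ and markings $p,q$, with the following properties.
\begin{enumerate}
\item They are invariant under isomorphisms, change sign with the orientation, and satisfy $\psi(F;p,q)+\psi(F;q,r)=\psi(F;p,r)$.
\item They are compatible with capping a boundary circle over which the bundle is trivial.
\item If $p$ and $q$ are admissible markings of a sided manifold $M$, then
\begin{equation}\label{E:change}
\tau_0(M,q)=\tau_0(M,p)+\sum_\sigma\psi(\sigma;p_\sigma,q_\sigma).
\end{equation}
\end{enumerate}
\end{proposition}

We construct $\psi$ by induction on the level.
In level $0$ we put $\psi(F;p,q)=\tau_0(F\times I;p,q)$, and the properties follow from those of $\tau_0$.
Suppose now that $\psi$ is defined in levels less than $n$, and that \eqref{E:change} holds whenever $p$ and $q$ differ only on sides of level less than $n$.

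We must prove \eqref{E:change} when $p$ and $q$ differ only on sides of level at most $n$.
The sides of higher level can be divided into pairs of pants by short sutures, which adds the same element to both sides of \eqref{E:change}.
If the bundle is trivial over some boundary circles of a surface $F$ of level $n$, we cap all of them and use (2) to define $\psi$ on $F$.
After attaching $2$--handles to $M$, it then suffices to consider the following situation, which we assume for $M$ and $F$ from now on: the sides of $M$ have level at most $n$, the surface $F$ has level $n$, and the bundle is non-trivial over every suture of $M$ and every component of $\Pa F$.
In particular all sides of level $n$ are active.

Let $N$ be any sided manifold with a fixed marking.
For a description $\D=(\F,p)$ of $N$ with exterior $M_\D$, all of whose surfaces have level less than $n$, put
\[
\tau(\D)=\tau_0(M_\D,p)+\sum_{S\in\F}\psi(S;p_S^-,p_S^+)\in T(N).
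\]
This element is invariant under $(n-1)$--moves.
For re-markings this is the induction hypothesis.
For insertions and deletions it follows from compatibility of $\tau_0$ with gluing, since \eqref{E:change} gives $\psi=\tau_0(S\times I)$ on close markings.
An ambient isotopy acts trivially on $T(N)$, because it does not change the images of vertices in $\Omega_G$, so that $\omega$ vanishes on the prisms it sweeps out.
Finally, $\tau(\D)$ can be computed from the punctured system.
Indeed, choose the markings of $S$ by capping markings of the punctured surface.
Then the term $\psi$ is represented by a chain in the punctured surface, and a chain defining $\tau_0$ for $M_\D$ also defines it for $M_\D^\circ$.

If $[p]=[q]$, define $\psi(F;p,q)$ to be $\tau$ of a stack from $p$ to $q$ in $F\times I$.
By Lemma~\ref{L:stack} this is well defined, and it has the properties in (1).
We use these elements to identify the torsors $T(F;p,q)$ for all $p,q$ with given galaxies $x,y$, and write $T(F;x,y)$ for the result.
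Using also $\psi$ in lower levels, we similarly obtain $T(M,x)$, where $x$ lists a galaxy for each side of level $n$.

\begin{lemma}\label{L:matching}
Let $p,q$ be admissible markings of $M$.
Suppose that some sides of level $n$ are matched in pairs by orientation reversing isomorphisms, under which the galaxies of $p$ agree and the galaxies of $q$ agree.
Suppose that $[p_\sigma]=[q_\sigma]$ on the other sides of level $n$.
Then $\tau_0(M,p)$ and $\tau_0(M,q)$ have the same image in the torsor of the manifold $N$ obtained by gluing the matched sides.
\end{lemma}

\begin{proof}
Mark the sides of $N$ by $q$.
The glued surfaces, together with parallel copies of the unmatched sides, form a system in $N$.
On it $p$ and $q$ define two descriptions which differ by a re-marking.
In each of them, replace all surfaces of level $n$ by stacks.
The values of $\tau$ on the results are the two images in question.
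The results are $\sim_n$--equivalent and have no surfaces of level $n$.
By Theorem~\ref{T:descriptions}(1) they are $\sim_{n-1}$--equivalent, so the values agree.
\end{proof}

We draw four consequences.
\begin{itemize}
\item[(a)] The element $\tau_0(M,p)\in T(M,x)$ depends only on the galaxies $x$ of $p$. This is the case in which no sides are matched. We denote the element by $\tau(M,x)$.
\item[(b)] Suppose that $x$ and $y$ differ only on a parallel pair $\sigma,\sigma'$. Then $\tau(M,y)$ is obtained from $\tau(M,x)$ by adding any $t\in T(\sigma;x_\sigma,y_\sigma)$ on $\sigma$ and $-t$ on $\sigma'$. To see this, match the sides by the product.
\item[(c)] An orientation preserving automorphism $\gamma$ of $F$ which fixes galaxies $x$ and $y$ acts trivially on $T(F;x,y)$. To see this, apply the lemma to $F\times I$ twice, matching its ends first by the identity and then by $\gamma$.
\end{itemize}
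For the fourth, define an \emph{end} $e$ of $F$ to consist of a manifold $M$, an isomorphism of $F$ with a side $\sigma$ not in a parallel pair, and galaxies of an admissible marking on the other sides of level $n$.
Put $Z_e=Z_\sigma$.
By $(\dagger)$ we can vary the galaxy on $\sigma$ within $Z_e$ and keep the others fixed.
So the equation $\tau(M,y)=\tau(M,x)+\psi_e(x,y)$ defines an additive family $\psi_e(x,y)\in T(F;x,y)$ for $x,y\in Z_e$.
We also allow \emph{trivial} ends, for which $Z_e$ is one galaxy and $\psi_e=0$.
\begin{itemize}
\item[(d)] For any two ends, $\psi_e=\psi_{e'}$ on $Z_e\cap Z_{e'}$. To see this, apply the lemma to $M\sqcup\overline{M'}$, matching the two copies of $F$.
\end{itemize}

\begin{lemma}\label{L:extension}
Let $\Gamma$ be the group of orientation preserving automorphisms of $F$.
There is an additive $\Gamma$--invariant family $\psi(x,y)\in T(F;x,y)$, defined for all galaxies, which agrees with $\psi_e$ on $Z_e$ for every end $e$.
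\end{lemma}

\begin{proof}
Using a base galaxy, choose any additive family $\psi^0$.
We look for $\psi(x,y)=\psi^0(x,y)+f(y-x)$, where $f$ is a homomorphism to $\A$ from the free abelian group on the galaxies.
The requirements prescribe $f$ on the elements $y-x$ with $x,y\in Z_e$, and on the elements $(\gamma y-\gamma x)-(y-x)$.
Since $\A$ is divisible, $f$ exists if the prescribed values add up to zero whenever finitely many of these elements do.

Such a relation can be arranged as a closed polygon whose vertices are galaxies.
Each side either joins two points of some $Z_e$, or is paired by an element $\gamma\in\Gamma$ with the reverse of another side.
(Several polygons can be joined by sides paired by the identity.)
Label the sides of the first kind by $\psi_e$, and each pair by $t$ and $-\gamma t$, with $t$ arbitrary.
We must show that the total label $o\in\A$ is zero.

We first express $o$ by internal data.
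Let $\Theta$ be the set of markings with at most $k$ simplices, each equipped with a curve homotopic to an edge loop of length at most $k$.
Here $k$ is a standard number so large that every curve occurs.
We measure distances in $\Theta$ using these curves.
Represent the endpoints of each side by elements of $\Theta$, compatibly with the pairings, and insert at every vertex a side belonging to a trivial end.
Gluing the paired sides gives an oriented surface $B$ of standard type with a homomorphism $\pi_1B\to\Gamma$.
All the vertices lie on $\Pa B$, which consists of the unpaired sides.
For each unpaired side, fix a geodesic joining its endpoints and a lift of its label to $\widetilde T$.

Consider an internal graph in $B$ which contains $\Pa B$ with its original vertices, and whose complementary regions are disks.
In the universal cover, label its new vertices equivariantly by elements of $\Theta$, those on $\Pa B$ being placed on the fixed geodesics.
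Label its edges equivariantly by elements of the torsors $\widetilde T$, so that the labels along each original boundary side add up to the fixed lift.
Add the total labels of all the regions.
Since every interior edge occurs twice with opposite orientations, the sum does not depend on the labels.
It is unchanged by subdivision, and any two graphs have a common subdivision.
So it always represents $o$.

Among the labeled graphs with a single region and no new vertex of valence less than $3$, choose one minimizing the total length of the interior edges.
By an Euler characteristic count it has finitely many edges.
Realize the boundary of its region as a geodesic polygon in $\mathcal{C}(F)$, using subsegments of the fixed geodesics for the boundary edges.
Let $E$ and $\gamma E$ be paired sides of infinite length.
We claim that $\gamma$ fixes the galaxies of both endpoints of $E$.

Let $v\in E$ be infinitely far from both endpoints.
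By hyperbolicity, $v$ is at finite distance from a point $v'$ on another side.
Suppose that $v'$ is not on $\gamma E$, or is infinitely far from $\gamma v$.
Add the diagonal $vv'$ to the graph, which cuts the region in two.
The two edges adjacent to $v$ along $E$ have infinite length and border different halves, while their partners are adjacent to $\gamma v$ and border the same half.
Hence one of these edges separates the two halves in $B$.
Erase it, and then eliminate new vertices of valence less than $3$.
The resulting graph is shorter, which is a contradiction.
Thus $d(v,\gamma v)$ is finite for all such $v$.
By saturation there is a finite $j$ such that $d(v,\gamma v)\le j$ for all $v\in E$ at distance at least $j$ from the endpoints.
This proves the claim.

Now label one side of each pair by $\psi^0$, and label the boundary edges by $\psi_e$, which is possible because $Z_e$ is convex.
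By the claim and (c), paired sides of infinite length join the same two galaxies in opposite directions and carry opposite labels.
Sides of finite length contribute nothing.
Therefore the boundary edges $[x_i,y_i]\subset Z_{e_i}$ satisfy
\[
\sum_i(y_i-x_i)=0,\qquad o=\sum_i\bigl(\psi_{e_i}(x_i,y_i)-\psi^0(x_i,y_i)\bigr).
\]
By hyperbolicity, the union of finitely many geodesics joining all the $x_i$ and $y_i$ is a finite tree up to finite error.
Each $[x_i,y_i]$ is a concatenation of edges of this tree, and these lie in $Z_{e_i}$.
By the first equation, each edge of the tree is traversed equally often in the two directions.
By (d), all the relevant $\psi_{e_i}$ agree on it.
Hence $o=0$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{P:psi}]
Apply Lemma~\ref{L:extension} to one surface in each isomorphism class, and transport the result by isomorphisms.
Then replace $\psi(F)$ by the average of $\psi(F)$ and $-\psi(\overline{F})$.
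This makes sense because $\A$ is a real vector space, and it keeps the values on ends.
We have now obtained (1) and (2) in level $n$.
By $(\dagger)$, we can pass from the galaxies of $p$ to those of $q$ through admissible markings, changing one unpaired side or one parallel pair at a time.
Equation \eqref{E:change} holds in the first case because $\psi$ extends $\psi_e$, and in the second by (b).
Together with (a), this completes the induction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:main}]
If the theorem fails for some $g$, a sequence of counterexamples gives an internal manifold $X$ with a trisection of standard genus $g$ and with $\|X\|$ infinite.
Take $G=\pi_1X$, the universal cover as the $G$--bundle, and $\omega$ as in \eqref{E:dual}.
Write $X=X_1\cup X_2\cup X_3$, with $\Pa X_i=H_i-H_{i+1}$ and $\Pa H_i=\Sigma$, taking indices mod $3$.
Triangulate $X$ compatibly and choose a point of the bundle over each vertex.
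This gives fundamental chains $z\in C_2(\Sigma)$, $h_i\in C_3(H_i)$ and $e_i\in C_4(X_i)$ with
\[
\Pa h_i=z,\qquad \Pa e_i=h_i-h_{i+1},\qquad \|X\|=\sum_i\omega(e_i).
\]

The manifold $\Pa X_i$ is a connected sum of at most $g$ copies of $S^1\times S^2$.
Its genus--$g$ Heegaard splitting is unique up to homeomorphism \cite{Waldhausen}, and so it is standard.
Choose a marking $p_i$ of $\Sigma$ which is standard in this splitting.
Using this standard structure, choose fundamental chains $c_i\in C_3^f(H_i)$ and $c_i'\in C_3^f(H_{i+1})$ with boundary $z_{p_i}$.
The group $\pi_1\Pa X_i$ is free, so Lemma~\ref{L:vanishing} applied to $C^f_*(\Pa X_i)$ gives $c_i-c_i'=\Pa b_i$ with $\omega(b_i)$ finite.

Choose $w_i\in C_3(\Sigma)$ with $\Pa w_i=z_{p_i}-z$, and then $d_i\in C_4(H_i)$ and $d_i'\in C_4(H_{i+1})$ with
\[
c_i=h_i+w_i+\Pa d_i,\qquad c_i'=h_{i+1}+w_i+\Pa d_i'.
\]
The chain $e_i+d_i-d_i'-b_i$ is a cycle in $C_4(X_i)$.
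It is a boundary because $\pi_1X_i$ is free.
Hence
\[
\omega(e_i)=\omega(d_i')-\omega(d_i)\quad\text{in }\A.
\]
Write $\psi(\Sigma;p_i,p_{i+1})=(w_{i+1}-w_i,\,a_i)$.
Additivity of $\psi$ gives $a_1+a_2+a_3=0$ in $\A$.
Both $p_i$ and $p_{i+1}$ are admissible for $H_{i+1}$, and
\begin{align*}
\tau_0(H_{i+1},p_i)&=(h_{i+1}+w_i,\ \omega(d_i')),\\
\tau_0(H_{i+1},p_{i+1})&=(h_{i+1}+w_{i+1},\ \omega(d_{i+1})).
\end{align*}
By \eqref{E:change}, we have $\omega(d_{i+1})=\omega(d_i')+a_i$ in $\A$.
Summing over $i$, we obtain
\[
\|X\|=\sum_i\bigl(\omega(d_i')-\omega(d_{i+1})\bigr)=-(a_1+a_2+a_3)=0\quad\text{in }\A.
\]
Thus $\|X\|$ is finite, which is a contradiction.
\end{proof}

\begin{corollary}\label{C:degree}
Let $X$ be a closed connected oriented $4$--manifold with $\|X\|>0$, and let $f_k\colon Y_k\to X$ be maps from closed connected oriented smooth $4$--manifolds with $|\deg f_k|\to\infty$.
Then $g(Y_k)\to\infty$.
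In particular, the trisection genus of a finite cover of a smooth such $X$ tends to infinity with the degree.
\end{corollary}

\begin{proof}
We have $\|Y_k\|\ge|\deg f_k|\cdot\|X\|$, so this follows from Theorem~\ref{T:main}.
\end{proof}

\begin{remark}
Connected sums show that $C(g)$ must grow at least linearly.
We do not know whether a linear bound holds.
Nor does our argument decide whether $\|X\|$ is bounded in terms of the number of handles of $X$, since it needs a bound on the genus of the surfaces involved.
\end{remark}

\end{document}
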